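\documentclass[11pt]{amsart}
\usepackage{geometry,amssymb,hyperref}
\numberwithin{equation}{section}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\ninv}{\mathrm{ninv}}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{Log canonical resolution and minimal model program for arbitrary foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14E30, 37F75}

\begin{abstract}
We prove that every foliation on a complex quasi-projective variety, of any rank and in any dimension, becomes log canonical on a $\Qq$-factorial klt birational model. On this model we can run the minimal model program, and the base-point-freeness theorem holds. Up to this modification, the minimal model program of Chen, Han, Liu and Xie therefore needs neither algebraic integrability nor any assumption on the singularities.
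\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All varieties are quasi-projective over $\mathbb C$.

\subsection{Main theorems}
A minimal model program (MMP) for foliations needs a class of singularities on which it runs, and a way to bring a given foliation into that class.

\medskip

\noindent\emph{The MMP for foliations.} Chen, Han, Liu and Xie \cite[Theorem B]{CHLX23} proved the cone, contraction, flip and base-point-freeness theorems, and the existence of good minimal models or Mori fiber spaces with an ample polarization, for $\Qq$-factorial F-dlt algebraically integrable foliations. This was extended to lc algebraically integrable foliations on klt varieties in \cite{LMX24}, and to the associated adjoint foliated structures in \cite{CHL+24,CHL+25}. For foliations that are not algebraically integrable, see the survey \cite{CS26a} and the recent papers \cite{CS26b,Li26}.

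\medskip

\noindent\emph{Resolution of foliations.} An algebraically integrable foliation has an F-dlt model by toroidalization \cite{AK00,ACSS21}. For other foliations, the reduction of singularities is due to Seidenberg \cite{Sei68} in dimension two, and to Cano \cite{Can04} and McQuillan--Panazzolo \cite{MP13} in dimension three. To our knowledge, the existence of a model with lc singularities was open in dimension $\geq4$, even in rank one.

\medskip

Our main result removes all these hypotheses. For a prime divisor $P$, we let $\epsilon_\Ff(P)=0$ if $P$ is $\Ff$-invariant and $\epsilon_\Ff(P)=1$ otherwise.

\begin{alphthm}\label{thm:A}
Let $X\to U$ be a projective morphism from a normal variety, $\Ff$ any foliation on $X$, and $B$ an $\Rr$-divisor with $0\leq\operatorname{mult}_PB\leq\epsilon_\Ff(P)$ for all $P$. Then there is a projective birational morphism $h\colon Y\to X$ from a $\Qq$-factorial klt variety with the following properties. Let $\Ff_Y:=h^{-1}\Ff$ and $B_Y:=h^{-1}_*B+\sum\epsilon_\Ff(E)E$, where $E$ runs over the $h$-exceptional prime divisors. Then $(Y,\Ff_Y,B_Y)$ is lc, and for any ample$/U$ $\Rr$-divisor $A$ on $Y$:
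\begin{enumerate}
\item The cone theorem, the contraction theorem and the existence of flips hold for $(Y,\Ff_Y,B_Y)/U$, and we can run a $(K_{\Ff_Y}+B_Y)$-MMP$/U$.
\item If $K_{\Ff_Y}+B_Y+A$ is nef$/U$, then it is semi-ample$/U$.
\item $K_{\Ff_Y}+B_Y+A$ has a good minimal model or a Mori fiber space over $U$.
\end{enumerate}
If $K_\Ff+B$ is $\Rr$-Cartier, we may choose $h$ to extract only divisors of discrepancy $\leq-\epsilon_\Ff(E)$. In particular, $h$ is then crepant if $(X,\Ff,B)$ is lc. If $(X,\Ff,B)$ is lc and $X$ is $\Qq$-factorial klt, we may take $Y=X$.
\end{alphthm}

In the setting of \cite[Theorem B]{CHLX23} the variety $X$ is $\Qq$-factorial klt, so that theorem is a special case with $Y=X$. The main content of Theorem \ref{thm:A} is the existence of $Y$.

\begin{alphthm}[Log canonical resolution]\label{thm:B}
Let $\Ff$ be a foliation on a normal variety $X$ and $D$ a reduced divisor on $X$. Then there is a projective birational morphism $h\colon Y\to X$ from a $\Qq$-factorial klt variety such that $(Y,\Gamma)$ and $(Y,h^{-1}\Ff,\Gamma^{\ninv})$ are lc. Here $\Gamma$ is the sum of $h^{-1}_*D$ and the exceptional prime divisors, and $\Gamma^\ninv$ is its non-invariant part.
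\end{alphthm}

The divisor $A$ cannot be removed from Theorem \ref{thm:A}(2) \cite[Example 5.4]{ACSS21}. One expects minimal models, not necessarily good, to exist without $A$. We do not prove this. What we show is that an MMP with ample scaling either terminates or has scaling numbers tending to $0$ (Theorem \ref{thm:mmp}). This gives Mori fiber spaces in the non-pseudo-effective case.

\subsection{Idea of the proofs}
We study the largest $t$ such that $(1-t)K_X+tK_\Ff$ is lc. Such adjoint structures were studied in \cite{SS23,CHL+24}, and the idea of approaching resolution through an ACC for these thresholds is McKernan's. We show that the threshold is computed by a divisor which can be extracted, that finitely many extractions increase it, and that it satisfies the ACC. The first step follows Xu's use of bounded complements \cite{Xu20}, and the last follows the local--global induction of \cite{HMX14}.

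The only input from foliation theory is Theorem \ref{thm:ext}. It refines the pseudo-effectivity theorem of Campana--P\u aun \cite{CP19} by controlling the base locus along a divisor. We prove it with Bergman kernels on coverings of the leaves. This is modeled on Ilyashenko's covering tubes and on Brunella's work in rank one \cite{Bru03}, combined with the methods of \cite{Ber06,BP08,GZ15}.

\medskip

\noindent\textbf{Structure of the paper.} Section \ref{sec:prelim} contains preliminaries. Section \ref{sec:ext} proves Theorem \ref{thm:ext}, and Section \ref{sec:mmp} deduces the MMP on klt varieties. Sections \ref{sec:thr} and \ref{sec:acc} treat the thresholds. Section \ref{sec:proofs} proves the main theorems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We follow \cite{BCHM10,CHLX23}. We identify a prime divisor $P$ over $X$ with its valuation, and write $P(D)$ and $P(\mathfrak a)$ for orders of vanishing. We denote the log discrepancy of a pair by $\ell_{X,\Delta}(P)$, and put $\ell_{\Ff,B}(P):=a(P,\Ff,B)+\epsilon_\Ff(P)$. Thus $(X,\Ff,B)$ is lc if and only if $\ell_{\Ff,B}\geq0$. These functions are extended homogeneously to positive multiples of $P$. If $(X,\Delta)$ is klt, $W$ is a resolution and $R$ is a divisor on $W$, then $\ell_W(P)$ and $|P(R)|$ are bounded by a constant multiple of $\ell_{X,\Delta}(P)$.

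For a rational $q$-form $\omega$, let $o_\omega(P)$ be its order along $P$ as a section of $\Omega^q(\log P)$. If $\omega$ defines $\Ff$, then $K_\Ff=K_X-\Div\omega$ and $o_\omega(P)=\operatorname{ord}_P\omega+1-\epsilon_\Ff(P)$. So if $K_\Ff+B=K_X+\Delta+N$, then
\begin{equation}\label{eq:ld}
\ell_{\Ff,B}(P)=\ell_{X,\Delta}(P)-o_\omega(P)-P(N).
\end{equation}
On an affine chart, we may wedge $\omega$ with a regular form to get a nonzero top form, and this does not decrease $o_\omega$. Hence there is an effective Cartier divisor $R$ such that
\begin{equation}\label{eq:lower}
\ell_{X,\Delta}(P)-o_\omega(P)-P(N)\geq-P(R)\quad\text{for all }P.
\end{equation}

We write singular metrics additively, as weights. The generic Lelong number along $P$ of the pullback of a plurisubharmonic (psh) weight $\phi$ is $\nu_P(\phi)$, normalized by $\nu_P(\log|f|^2)=P(f)$.

\subsection{Results that we use}
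Besides the MMP for klt pairs \cite{BCHM10}, we use the following.

\smallskip

(R1) \cite{GZ15}. Let $\zeta\colon S\to\mathbb D$ be a submersion from a Stein manifold to the unit disc and $\phi$ a psh function. A holomorphic top form $f$ on $\zeta^{-1}(0)$ with $\int|f|^2e^{-\phi}\leq1$ extends to a relative top form whose squared fiberwise norms have average $\leq1$ over $\mathbb D$.

(R2) \cite[Theorem 2.8, Remark 2.9(b)]{Dem16}. Let $S_0$ be a closed submanifold of codimension $c$ in a Stein manifold $S$. Let $\Psi\leq0$ be smooth on $S\setminus S_0$ and locally equal to $c\log|u|^2+\Psi_0$ near $S_0$, where $u$ is a system of $c$ local equations and $\Psi_0$ is smooth. Let $\chi$ be a weight on a line bundle $M$ such that $\chi+\Psi$ and $\chi+(1+\delta)\Psi$ are psh for some $\delta>0$. Then a section $f$ of $(K_S+M)|_{S_0}$ extends to a section $F$ with
$$\int_S\frac{|F|^2e^{-\chi-\Psi}}{1+\Psi^2}\leq C(c,\delta)\int_{S_0}|f/du|^2e^{-\chi-\Psi_0},$$
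provided that the right side is finite.

(R3) \cite{Laz04}. On a smooth variety $W$ we have
$$cP(\mathfrak a_\bullet)-\ell_W(P)\leq P(\mathcal J(\mathfrak a_\bullet^c))\leq cP(\mathfrak a_\bullet),\qquad P(\mathcal J(\phi))\geq\nu_P(\phi)-\ell_W(P).$$
There is a fixed relatively ample $H_0$ such that $\mathcal J(\|L\|)\otimes\Oo(L+H_0)$ is relatively generated for all $L$. The same holds for multiplier ideals of ideals pulled back from the base and, if $W$ is projective, of psh weights on $L$.

(R4) \cite[Theorems 1.1, 1.5]{HMX14}. In fixed dimension and with coefficients in a DCC set, lc thresholds satisfy the ACC, and projective lc pairs with $K+\Delta\equiv0$ have coefficients in a finite set.

(R5) \cite[Theorem 1.1]{Bir21}, \cite[Theorem 1.8]{Bir19}. For $\delta>0$, the $\delta$-lc Fano varieties of fixed dimension are bounded. If $Y$ is of Fano type over $X$, $(Y,\Delta)$ is lc with coefficients in a finite set of rational numbers, and $-(K_Y+\Delta)$ is nef$/X$, then over any point of $X$ there is an $n$-complement $\Delta^+\geq\Delta$. Here $n$ depends only on the dimension and the set.

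(R6) Let $(X,\Delta)$ be $\Qq$-factorial klt and $E$ exceptional over $X$. If $\ell_{X,\Delta+\Theta}(E)<1$ for a klt pair $(X,\Delta+\Theta)$ with $\Theta\geq0$, then by \cite[Corollary 1.4.3]{BCHM10} there is a $\Qq$-factorial $\pi\colon Y\to X$ with exceptional locus $E$ and $-E$ ample$/X$. We call it the \emph{extraction} of $E$. It is unique. Hence if $\ell_{X,\Delta+\Theta}(E)$ can be made arbitrarily small, then $(Y,\pi^{-1}_*\Delta+cE)$ is klt for $0\leq c<1$ and lc for $c=1$.

\section{An extension theorem for foliations}\label{sec:ext}

\subsection{Leafwise Bergman kernels}
Let $\Ff$ be a foliation of rank $r$ and corank $q$ on a smooth projective variety $W$, with regular locus $W^\circ$. Let $\Pp$ be either $\det N_\Ff$, or $\det N_\Ff(-E)$ for a smooth invariant prime divisor $E$. If a local submersion $w=(w_1,\dots,w_q)$ defines $\Ff$, then the dual of $dw_1\wedge\dots\wedge dw_q$ is a frame of $\Pp$. In the second case, near $E=\{w_1=0\}$, we first divide this form by $w_1$. A \emph{flat frame} is the product of such a frame with a nowhere vanishing first integral.

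For $x\in W^\circ$, choose germs at $x$ of $w$ and of a flat frame $e$. They can be continued along all paths in the leaf of $x$. The resulting germs form a Galois covering $\tilde\Ll_x$ of the leaf, independent of the choices. Let $L$ be a line bundle, $a\in\Rr$, and $\phi$ a psh weight on $L+a\Pp$. On $\tilde\Ll_x$, $\phi-a\log|e|^2$ is a weight on $L$. Define
$$\Bb(\phi)(x):=a\log|e(x)|^2+\sup\Big\{\log|f(x)|^2\ \Big|\ f\in H^0(\tilde\Ll_x,K_\Ff+L),\ \int|f|^2e^{-\phi}|e|^{2a}\leq1\Big\}.$$
Another choice multiplies $e$ by a constant on $\tilde\Ll_x$, so $\Bb(\phi)$ is well defined.

\begin{prop}\label{prop:berg}
The part of $\tilde\Ll_x$ over a sufficiently small affine open set $\Omega\subset W^\circ$ is Stein. If $\Bb(\phi)\not\equiv-\infty$, then it extends to a psh weight on $K_\Ff+L+a\Pp$ over $W$, and
$\nu_P(\Bb(\phi))\geq\nu_P(\phi)-\ell_\Ff(P)$ for all $P$ over $W$.
\end{prop}

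\begin{proof}
Take $\Omega\ni x$ on which $L$ and $\Pp$ are trivial and on which there are functions $z=(z_1,\dots,z_r)$ giving local coordinates on the leaves. Let $\mathcal R$ be the connected component of the germ $(w,e)$ in the \'etal\'e space of the analytic sheaf $\Oo_\Omega^{q+1}$. As a domain of existence, it is locally Stein over $\Omega$, hence Stein \cite{DG60}. So is $\mathcal R':=\{e\,dz\wedge dw\neq0\}$. For $x'$ near $x$, the component through $x'$ of the fiber of $w\colon\mathcal R'\to\mathbb C^q$ is the part of $\tilde\Ll_{x'}$ over $\Omega$. This proves the first assertion.

Holomorphic $L^2$ forms extend across analytic subsets. So near $x$, $\Bb(\phi)-a\log|e|^2$ is the logarithm $b$ of the fiberwise weighted Bergman kernel of $w$. By Montel's theorem and Fatou's lemma, $b$ is upper semicontinuous, and it is psh on the fibers. Let $x(\zeta)$ be a small affine disc in the coordinates $(z,w)$, not contained in a fiber. Extend an extremal form at $x(0)$ by (R1) to $F$ on the preimage of the disc $w(x(\zeta))$. Then
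$$b(x(\zeta))\geq\log|F(x(\zeta))|^2-\log\|F\|^2_\zeta.$$
By Jensen's inequality, the average of the right side is at least $b(x(0))$. Thus $\Bb(\phi)$ is psh on $W^\circ$. It extends to $W$ since $W\setminus W^\circ$ has codimension $\geq2$.

As $\Bb(\phi)$ can be computed over $\Omega$, we may estimate it on a smooth model containing $P$. Work near a general point of $P$, with local equation $y$. We have $\phi\leq\nu_P(\phi)\log|y|^2+O(1)$, and we may take $e$ to be $y^j$ times a frame, for some $j\in\mathbb Z$. Apply the mean value inequality on a polydisc in the leaf. If $P$ is invariant, we use a polydisc of fixed size. Otherwise we use radius $|y|/2$ in the $y$-direction. In both cases
$$\Bb(\phi)\leq(\nu_P(\phi)-\epsilon_\Ff(P))\log|y|^2+O(1)$$
in a frame of the foliated canonical bundle of that model. Passing to a frame of $K_\Ff$ subtracts the discrepancy $a(P,\Ff)$, which gives the inequality.
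\end{proof}

\subsection{Two lemmas}
A foliation is \emph{purely transcendental} if no positive-dimensional subvariety through a very general point is tangent to it. The first lemma uses the differentiation method of \cite{EKL95}.

\begin{lem}\label{lem:sesh}
Let $\Gg$ be a purely transcendental foliation of rank $r\geq1$ on a smooth projective variety $Z$. Let $H$ be very ample and $M\in\mathbb N^+$. Then for $d\gg0$ and general $z\in Z$, the sections of $dH$ that vanish at $z$ to order $\geq Md$ along the leaf have $z$ as an isolated common zero.
\end{lem}

\begin{proof}
Let $U_j(z)\subset H^0(dH)$ consist of the sections with leafwise order $\geq j$ at $z$. It has codimension $\leq j^r$. Over a dense open set $Z^\circ$, these spaces form vector bundles $U_j$ for $j\leq(M+1)d$. Differentiation in $z$ along $\Gg$ maps sections of $U_j$ to sections of $U_{j-1}$.

Suppose that the assertion fails for $d$. Then the set of $(z,y)\in Z^\circ\times Z$ such that $U_{Md}(z)$ vanishes at $y$ has a component $\mathcal Z$ which contains the diagonal and has dimension $\dim Z+c$ with $c\geq1$. Let $w$ define $\Gg$ near a general point $z_0$. Consider the map $\Phi(z,y):=(w(z),y)$ on $\mathcal Z$ near $(z_0,z_0)$.

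If $\Phi$ has rank $\leq\dim Z$, then its fiber through $(z_0,z_0)$ has dimension $\geq c$. So the $c$-dimensional algebraic set $\{z\mid(z,z_0)\in\mathcal Z\}$ has a branch in the leaf of $z_0$, which is impossible.

Hence there is a germ of submanifold $\Sigma\subset\mathcal Z$ of dimension $r+1$, at some point $(z,y)$, on which $w(z')$ is constant and which embeds into the second factor. Let $f\in U_{(M+1)d}(z)$, and extend it to a local section $f_{z'}$. For $(z',y')\in\Sigma$, the leafwise $z'$-derivatives of $f_{z'}$ of order $\leq d$ vanish at $y'$. By Taylor's formula,
$$f(y')=O(|z-z'|^{d+1})=O(|y-y'|^{d+1}).$$
Since $dH$ separates $d$-jets, $U_{(M+1)d}(z)$ has codimension at least $\binom{d+r+1}{r+1}$. This exceeds $((M+1)d)^r$ for $d\gg0$, a contradiction.
\end{proof}

\begin{lem}\label{lem:peak}
Let $V$ be smooth projective with a K\"ahler form $\omega_V$, $D$ an snc divisor with affine complement, and $\tilde V\to V\setminus D$ a connected Galois covering, possibly infinite. There is $c_0>0$ with the following property. Let $\chi$ be a weight on a line bundle $M$ on $V$ with $dd^c\chi\geq c_0\omega_V$ and $e^{-\chi}\in L^p_{\rm loc}$ for some $p>1$. Then for every $\gamma>0$ there is $c_\gamma>0$ such that, for all $y\in\tilde V$, some $f\in H^0(\tilde V,K_V+M)$ satisfies
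$$\int|f|^2e^{-\chi}\leq1,\qquad\|f(y)\|\geq c_\gamma\|s_D(y)\|^{\gamma}.$$
Here $\|\cdot\|$ refers to smooth metrics on $V$.
\end{lem}

\begin{proof}
We may assume that $\gamma$ is small. Cover $V$ by finitely many polydiscs $O'\Subset O$ with $D\cap O=\{z_1\cdots z_l=0\}$, and let the image $\bar y$ of $y$ lie in $O'$. The component $\tilde O\ni y$ of the preimage of $O$ corresponds to a subgroup $\Lambda\subset\mathbb Z^l$ that depends only on $O$. Let $\alpha_1,\dots,\alpha_b$ be a basis of the integer vectors orthogonal to $\Lambda$. The functions $\zeta_j:=\sum_i\alpha_{ji}\log(z_i/z_i(y))$, with $\zeta_j(y)=0$, are single valued on $\tilde O$. On each fiber, $(\zeta_j)$ takes values in a coset of $(2\pi i\mathbb Z)^b$, with bounded multiplicities.

Put $g:=\prod_j\sinh(\beta\zeta_j)/(\beta\zeta_j)$ with $0<\beta\ll\gamma$. Then $g(y)=1$. Since $|\sinh(\zeta)/\zeta|\leq2e^{|\operatorname{Re}\zeta|}/(1+|\zeta|)$, the sum of $|g|^2$ over each fiber is at most $C\|s_D\|^{-2\gamma}\|s_D(y)\|^{-2\gamma}$. By H\"older's inequality, this function is integrable against $e^{-\chi}$.

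Let $\theta$ be a cut-off function on $O$ which equals $1$ near $\overline{O'}$. For $c_0$ large, independently of $y$, the weight $\chi+\theta\dim V\log|z-\bar y|^2$ has curvature $\geq\omega_V$. On the Stein manifold $\tilde V$, solve $\bar\partial u=\bar\partial(\theta g\,dz)$ with H\"ormander's estimate for this weight. Then $u(y)=0$, and $\theta g\,dz-u$ has squared norm at most $C'\|s_D(y)\|^{-2\gamma}$. Rescaling gives $f$.
\end{proof}

\subsection{The extension theorem}

\begin{thm}\label{thm:ext}
Let $\Ff$ be a foliation on a smooth projective variety $W$. Let $E$ be a prime divisor and $\Delta\geq0$ an $\Rr$-divisor such that $(W,E+\Delta)$ is log smooth and lc, and $\lfloor\Delta\rfloor=0$. Let $H$ be an ample $\Rr$-divisor with $E\not\subset\mathbf B_+(K_W+E+\Delta+H)$. Put $B:=\epsilon_\Ff(E)E+\Delta$. Then for every $\delta>0$ there is $0\leq\Theta\sim_\Rr K_\Ff+B+H$ such that $E(\Theta)=0$ and
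$$P(\Theta)\geq-\ell_{\Ff,B}(P)-\delta\ell_W(P)\quad\text{for all $P$ over $W$}.$$
\end{thm}

\begin{proof}
The cases $\Ff=0$ and $\Ff=T_W$ are clear, so we exclude them. Put $\epsilon:=\epsilon_\Ff(E)$.

\medskip

\noindent\textbf{Step 1}. We choose a model. The restricted foliation $\Ff_E$ is the pullback of a purely transcendental foliation $\Gg$, of rank $r'\geq0$, under a dominant map $p\colon E\dashrightarrow Z$ with irreducible general fibers \cite[\S2.3]{LPT18}. We take $Z$ smooth projective. Let $\Omega\subset W^\circ\setminus\Supp\Delta$ be a small affine open set that meets $E$, such that $p$ is smooth on $E\cap\Omega$, $\Gg$ is regular on the image, and $E\cap\Omega$ is transverse to $\Ff$ if $\epsilon=1$.

We may blow up outside $\Omega$. Indeed, let $\mu\colon W'\to W$ be such a log resolution. Take a small exceptional $\zeta\geq0$ such that $H':=\mu^*H-\zeta$ is ample. Let $E'+\Delta'$ be the sum of $\zeta$ and the positive part of the crepant pullback of $E+\Delta$. The hypotheses are preserved. If $\Theta'$ is a solution on $W'$, then $\mu_*\Theta'$ is a solution on $W$, since
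$$P(\mu_*\Theta')=P(\Theta')+\ell_{\Ff',B'}(P)-\ell_{\Ff,B}(P)+P(\zeta).$$
So we may assume that $p$ is a morphism, $D:=W\setminus\Omega$ is a divisor, and $D+E$ is snc.

Increase $\Delta$ slightly at the expense of $H$, and set aside a small ample part of $H$. We may then assume that $\Delta$ and $H$ are rational, and it suffices to find $\Theta\sim_\Rr K_\Ff+B+H+H_1$ for a given ample $H_1$. Let
$$\Pp:=\det N_\Ff(-(1-\epsilon)E),\qquad K_s:=K_W+E+\Delta+H+s\Pp,$$
so that $K_1=K_\Ff+B+H$. Write $K_0\sim_\Qq Q+G$ with $Q$ ample, $G\geq0$ and $E(G)=0$. Fix smooth weights $\phi_Q,\phi_H,\phi_G,\phi_E$, where the first two are strictly psh and $\log|s_E|^2\leq\phi_E$.

\medskip

\noindent\textbf{Step 2}. We choose a fiber of $p$. Let $\omega_Z$ be a Fubini--Study form, and take $\beta>0$ with $dd^c\phi_H\geq2\beta p^*\omega_Z$ on $E$. Let $z\in Z$ be general, $V:=p^{-1}(z)$ and $V^\circ:=V\cap\Omega$. Choose coordinates $(u,w')$ centered at $z$ such that $w'$ defines $\Gg$.

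Suppose that $r'>0$. Apply Lemma \ref{lem:sesh} with $\beta M>r'$, and let $f_i$ be a basis of the resulting space of sections. On the leaf of $z$, with its manifold topology, $\frac\beta d\log\sum\|f_i\|^2$ has an isolated pole at $z$ with Lelong number $>r'$. For $C\gg0$, take its regularized maximum with $r'\log|u|^2-C$ inside a small ball, and with $-C$ outside. After subtracting a constant, we obtain a function $\psi\leq0$ on the leaf. It is smooth away from $z$, satisfies $dd^c\psi\geq-\beta\omega_Z$, and equals $r'\log|u|^2+\mathrm{const}$ near $z$.

On $E\cap\Omega$, adjunction identifies $K_\Ff+\epsilon E$, $K_W+E$ and $\Pp$ with $K_{\Ff_E}$, $K_E$ and $\det N_{\Ff_E}$, and it respects flat frames. Along $V^\circ$, the forms $du$ and $du\wedge dw'$ identify the first two bundles with $K_V$, and $e:=(dw')^{-1}$ is a single valued flat frame of $\Pp$.

Let $\tilde\Ll$ be the part over $\Omega$ of $\tilde\Ll_x$ for some $x\in V^\circ$. Let $\tilde V\subset\tilde\Ll$ be a component of the preimage of $V^\circ$, and $\tilde\Ll_E\supset\tilde V$ the component of the preimage of $E$. Then $\tilde\Ll_E=\tilde\Ll$ if $\epsilon=0$, and it is a smooth hypersurface if $\epsilon=1$. All these manifolds are Stein. We scale the flat frame on $\tilde\Ll$ so that it restricts to $e$ on $\tilde V$.

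\medskip

\noindent\textbf{Step 3}. We iterate the Bergman kernel. Fix a sufficiently large and divisible integer $k$, and a small $\delta_1>0$. Call a psh weight $\phi$ on $K_s$ \emph{good} if
\begin{enumerate}
\item[(a)] for every $\gamma>0$ there is a constant $C_\gamma$ such that, on $V^\circ$,
$$\phi-s\log|e|^2\geq\phi_Q+\log|s_G|^2+\gamma\log\|s_D\|^2-C_\gamma;$$
\item[(b)] $\nu_P(\phi)\geq-s\,(\ell_{\Ff,B}(P)+\delta_1P(E))$ for all $P$.
\end{enumerate}
The weight $\phi_Q+\log|s_G|^2$ on $K_0$ is good. Given a good weight $\phi$ on $K_s$, we construct one on $K_{s'}$, where $ks'=1+(k-1)s$.

Consider the line bundle $L:=kK_0+\Pp-K_\Ff=(k-1)K_0+\Delta+H+\epsilon E$. The weight
$$\Phi:=(k-1)\phi+\log|s_\Delta|^2+\phi_H+\epsilon\big((1-\delta_1)\log|s_E|^2+\delta_1\phi_E\big)$$
on $L+(k-1)s\Pp$ is psh. Put $\phi':=\frac1k\Bb(\Phi)$. Once we prove (a) for $\phi'$, Proposition \ref{prop:berg} shows that it is a psh weight on $K_{s'}$ satisfying (b).

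On $\tilde\Ll$, put $\Phi_0:=(k-1)(\phi-s\log|e|^2)+\log|s_\Delta|^2+\phi_H$. For small $\gamma_0>0$, Lemma \ref{lem:peak} applies to the weight
$$\chi:=(k-1)(\phi_Q+\gamma_0\log\|s_D\|^2)+\log|s_\Delta|^2+\phi_H-\phi_G$$
on $kQ|_V-K_V$. Given $y\in\tilde V$ and $\gamma>0$, let $f$ be the resulting section of $kQ$. By (a) for $\phi$, the section $fs_{kG}$ of $kK_0$ has norm bounded independently of $y$ with respect to $\Phi_0$.

If $r'=0$, then $\tilde\Ll_E=\tilde V$. If $r'>0$, extend $fs_{kG}$ by zero to the rest of the preimage of $V^\circ$, and then to $\tilde\Ll_E$ by (R2) with $\Psi=\psi\circ p$ and weight $\Phi_0$. If $\epsilon=1$, extend further to $\tilde\Ll$ by (R2) with $\Psi=\log|s_E|^2-\phi_E$ and weight $\Phi_0+\phi_E$. In both cases, the curvature condition follows from the positivity of $\phi_H$.

We have $e^{-\Psi}/(1+\Psi^2)\geq c\,e^{-(1-\delta_1)\Psi}\geq c$ for some $c>0$. So we obtain a section of $K_\Ff+L$ on $\tilde\Ll$ which restricts to $fs_{kG}\otimes e$ on $\tilde V$, and whose norm in the definition of $\Bb(\Phi)$ is bounded independently of $y$. Evaluating it at $y$ gives (a) for $\phi'$.

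\medskip

\noindent\textbf{Step 4}. Since $1-s'=(1-\frac1k)(1-s)$, there are good weights $\phi$ on $K_s$ for rational $s$ arbitrarily close to $1$. By (a), $\mathcal J(m\phi)$ is trivial along $V^\circ$ for all $m$. For $m$ large and divisible, take a general section of $\mathcal J(m\phi)\otimes\Oo(mK_s+H_0)$, using (R3). Divide its divisor by $m$, and add a general effective representative of the ample class $H_1+(1-s)\Pp-\frac1mH_0$. The sum $\Theta$ satisfies $E(\Theta)=0$ and $P(\Theta)\geq\nu_P(\phi)-\frac1m\ell_W(P)$. By (b) and \eqref{eq:lower}, it has the required property when $\delta_1$, $1-s$ and $\frac1m$ are small.
\end{proof}

\subsection{The singular relative case}

\begin{prop}\label{prop:touch}
Let $(X,\Delta)/U$ be a pair and $(X,\Ff,B)/U$ a foliated triple with $B\geq\Delta^\ninv$. Let $D$ be an $\Rr$-Cartier $\Rr$-divisor on $X$, $\pi\colon W\to X$ a resolution, and $Z,\tau\geq0$ $\Rr$-divisors on $W$. Assume that $\pi^*D-Z$ and $\pi^*(K_X+\Delta+D)-\tau$ are nef$/U$. Assume that
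$$P(Z)\leq\ell_{X,\Delta}(P)+P(\tau)$$
for all $P$ centered over an open set $U^\circ\subset U$, with equality for one such divisor $E$. Then for any ample$/U$ $A$ and any $\delta>0$, there is $0\leq\Theta\sim_{\Rr,U}K_\Ff+B+D+A$ such that
$$E(\Theta)\leq E(Z)-\ell_{\Ff,B}(E)+\delta,\qquad P(\Theta)\geq P(Z)-\ell_{\Ff,B}(P)-\delta\ell_W(P)\ \text{ for all $P$ over $X$}.$$
\end{prop}

\begin{proof}
We may replace $W$ by a higher model which contains $E$ and on which all the divisors below have snc support. Write $K_W+\Delta_W=\pi^*(K_X+\Delta)$ and $K_{\Ff_W}+B_W=\pi^*(K_\Ff+B)$. Take a small $\zeta\geq0$ such that $\pi^*A-\zeta$ is ample$/U$, and put $H:=\pi^*(D+A)-Z-\zeta$. Let $\Gamma$ be the closure of the positive part of $(\Delta_W+Z-\tau)|_{U^\circ}$. Put $\Delta_1:=(1-\gamma)(\Gamma-E)$ with $0<\gamma\ll1$, and $B_1:=\epsilon_\Ff(E)E+\Delta_1$.

Over $U^\circ$, $K_W+E+\Delta_1+H$ is the sum of an ample divisor and an effective divisor that does not contain $E$. Choose a log smooth compactification of $W$, over a compactification of $U$, on which $H$ extends, up to $\sim_{\Rr,U}$, to an ample divisor. After adding to $H$ the pullback of a sufficiently ample divisor from the base, Theorem \ref{thm:ext} applies. It gives $\Theta_W\sim_{\Rr,U}K_{\Ff_W}+B_1+H$ on $W$. Then
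$$\Theta_W+B_W-B_1+Z+\zeta=\pi^*\Theta$$
for some $\Theta\sim_{\Rr,U}K_\Ff+B+D+A$, and $\Theta$ satisfies both inequalities.

It remains to make $\Theta$ effective. A prime divisor $P$ on $X$ with $P(\Theta)<0$ is a component of $B_1$. If $P$ is not invariant, then $P(B_1)\leq P(\Delta+Z)\leq P(B+Z)$, so $P(\Theta)\geq0$. If $P$ is invariant, then $P(\Theta)\geq-\delta$ by the second inequality. So it suffices to run the argument with $A/2$ and a much smaller $\delta$, add a small multiple of a fixed effective Cartier divisor, and add a general representative of the remaining ample class.
\end{proof}

\section{Minimal model program on klt varieties}\label{sec:mmp}

In this section, $(X,\Ff,B)/U$ is an lc foliated triple, $X$ is $\Qq$-factorial klt, and $K:=K_\Ff+B$. All positivity is over $U$.

\subsection{From foliations to pairs}

\begin{prop}\label{prop:pair}
Let $A$ be ample and $0<\theta<1$. Then there is $C>0$ with the following property. Let $L=K+A_1$ with $A_1-A$ nef. Let $\tau\geq0$ be a divisor on a resolution $\pi$ such that $\pi^*L-\tau$ is nef. Then there is a big $\Theta\geq0$ such that
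$$K_X+\Theta\sim_{\Rr,U}CL-\theta A,\qquad\ell_{X,\Theta}(P)+CP(\tau)>0\ \text{ for all }P.$$
\end{prop}

\begin{proof}
For a big divisor $D$, let $\sigma_P(D)$ be its asymptotic order of vanishing along $P$. For each $\gamma>0$, there is $Z\geq0$ on a resolution such that
\begin{equation}\label{eq:approx}
\pi^*D-Z\text{ is nef},\qquad\sigma_P(D)\leq P(Z)\leq\sigma_P(D)+\gamma\ell_X(P)\ \text{ for all }P.
\end{equation}
Indeed, write $\pi^*D\sim_{\Rr,U}H+G$ with $H$ ample and $G\geq0$. For $0<\gamma'\ll\gamma$, choose a $\Qq$-divisor $D'$ close to $(1-\gamma')\pi^*D+\frac{\gamma'}2H$. By (R3), we may take for $Z$ the sum of $\gamma'G$ and $\frac1m$ times the divisor of $\mathcal J(\|mD'\|)$, with $m$ large and divisible.

Fix $\theta'\in(\theta,1)$. Choose $C$ so that $D_0:=(C(1-\theta')-\theta')A-K_X$ is ample, and put $D_s:=D_0+s(L-(1-\theta')A)$. Then
$$K_X+D_s+\theta'A=sL+(C-s)(1-\theta')A.$$
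Let $0\leq s\leq C$. Suppose that $Z\geq0$, that $\pi^*D_s-Z$ is nef, and that $P(Z)\leq\ell_X(P)+sP(\tau)$ for all $P$. Apply Proposition \ref{prop:touch} to $D_s+\theta'A$ and $s\tau$. Since $\ell_{\Ff,B}\geq0$, we get:
\begin{enumerate}
\item[(i)] if equality holds for $P=E$, then $\sigma_E(D_{s+1}+A')\leq E(Z)$ for every ample $A'$;
\item[(ii)] in any case, $D_{s+1}$ is pseudo-effective.
\end{enumerate}
For (ii), use $X\times\mathbb A^1$ over $U\times\mathbb A^1$, with $E=X\times\{0\}$ and with $Z+E$ in place of $Z$.

On the interval where $D_s$ is big, $\rho(s):=\sup_P(\sigma_P(D_s)-sP(\tau))/\ell_X(P)$ is finite and convex, and $\rho(0)=0$. We claim that $D_s$ is big and $\rho(s)<1$ for $0\leq s\leq C$. Otherwise, let $s_0$ be the first value where this fails. By \eqref{eq:approx} and (ii), $D_{s_0}$ is big, so $\rho(s_0)=1$.

Take $Z$ as in \eqref{eq:approx} for $D_{s_0}$, with $\gamma<1/(C+1)$. The maximum $\lambda$ of $P(Z-s_0\tau)/\ell_X(P)$ lies in $[1,1+\gamma]$ and is attained at some $E$. In particular $E(Z)\geq\ell_X(E)>0$. Apply (i) to $s:=s_0/\lambda$ and $Z/\lambda$. Since $D_0$ is ample and $s_0<s+1$, convexity gives
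$$(1-\gamma)E(Z)\leq\sigma_E(D_{s_0})\leq\frac{s_0}{s+1}\cdot\frac{E(Z)}\lambda\leq\frac C{C+1}E(Z).$$
This contradiction proves the claim.

By \eqref{eq:approx}, there is now $Z\geq0$ with $\pi^*D_C-Z$ nef and $P(Z)<\ell_X(P)+CP(\tau)$ for all $P$. The divisor $\pi^*(D_C+(\theta'-\theta)A)-Z$ is nef and big. Write it as a small effective divisor plus a general ample one, add $Z$, and push forward to get $\Theta$.
\end{proof}

\subsection{Running the MMP}

\begin{thm}\label{thm:mmp}
Let $A$ be an ample $\Rr$-divisor on $X$.
\begin{enumerate}
\item There are only finitely many $(K+A)$-negative extremal rays. Each $K$-negative extremal ray is spanned by a rational curve $\Sigma$ with $-K\cdot\Sigma\leq2\dim X$. Its contraction exists, and so does the flip if the contraction is small. A divisorial contraction or a flip yields an lc foliated triple on a $\Qq$-factorial klt variety.
\item If $K+A$ is nef, then it is semi-ample.
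\item Any $K$-MMP with scaling of $A$ terminates or has scaling numbers tending to $0$. Moreover, $K+A$ has a good minimal model or a Mori fiber space.
\end{enumerate}
\end{thm}

\begin{proof}
(2) follows from Proposition \ref{prop:pair} with $\tau=0$ and the base-point-freeness theorem for klt pairs.

(1) An exposed $(K+A)$-negative ray $R$ has a supporting divisor $L=K+A_1$ with $A_1-A$ ample. By Proposition \ref{prop:pair}, there is a klt pair $(X,\Theta)$ such that $K_X+\Theta$ agrees with $-\theta A$ on $R$. So $R$ is spanned by a rational curve with $\theta A\cdot\Sigma\leq2\dim X$. Hence there are only finitely many such rays. Exposed rays are dense among extremal rays, so every $K$-negative extremal ray is exposed.

Using $A_1$ in place of $A$ and letting $\theta\to1$ gives the bound on $-K\cdot\Sigma$. The contraction and the flip are those of $(X,\Theta)$. The foliated triple stays lc by the negativity lemma.

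(3) Let $X\dashrightarrow X_j$ be a sequence of steps with scaling of $A$, all with scaling numbers $\geq\lambda\geq1$, such that $K_j+\lambda A_j$ is nef. On a common resolution, with maps $p$ to $X$ and $q$ to $X_j$, we have
$$p^*(K+\lambda A)=q^*(K_j+\lambda A_j)+\tau,\qquad\tau\geq0.$$
Apply Proposition \ref{prop:pair} with $\theta=\frac12$, and take $A$ general in its class. The log discrepancy of $P$ for $(X_j,\Theta_j+\frac12A_j)$ is $\ell_{X,\Theta+A/2}(P)+CP(\tau)>0$. So this pair is klt with $\Theta_j$ big, and
\begin{equation}\label{eq:Xj}
K_{X_j}+\Theta_j+\tfrac12A_j\sim_{\Rr,U}C(K_j+\lambda A_j).
\end{equation}
Here $C$ is independent of $j$ and $\lambda$.

Suppose that the MMP is infinite and that the scaling numbers have a positive limit. After rescaling $A$, the limit is $1$. For $j\gg0$ we may take $\lambda<1+\frac1{2C}$. By \eqref{eq:Xj}, the remaining steps form a $(K_{X_j}+\Theta_j)$-MMP with scaling of $\frac12A_j$. This terminates by \cite{BCHM10}, a contradiction.

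Finally, stop the MMP as soon as $K_j+A_j$ is nef. Either we reach a $(K+A)$-Mori fiber space first, or \eqref{eq:Xj} with $\lambda=1$ shows that $K_j+A_j$ is semi-ample.
\end{proof}

\section{Interpolated thresholds}\label{sec:thr}

\subsection{Standard structures}
Restricting a foliation to an invariant divisor can destroy log canonicity. We therefore keep the normal direction, as an extra torus factor. Fix $t\in(0,1]$.

\begin{defn}
A \emph{standard structure} $(X,\Delta,N,\omega)$ consists of
\begin{itemize}
\item a $\Qq$-factorial klt variety $X$ and a $\Qq$-divisor $N$,
\item a divisor $\Delta=\sum(1-1/m_P)P$ with $m_P\in\mathbb N^+\cup\{\infty\}$, and
\item a form $\omega=\sum_I\omega_I\wedge d\log u_I$ which defines a foliation on $X\times\mathbb T$. Here $\mathbb T$ is a torus with coordinates $u_1,\dots,u_k$, $k\geq0$, and the $\omega_I$ are rational forms on $X$.
\end{itemize}
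We put $o(P):=\min_Io_{\omega_I}(P)$ and $\varphi(P):=o(P)+P(N)$. For each prime divisor $P$ on $X$ we require:
\begin{enumerate}
\item[(a)] If $m_P=\infty$, then $\varphi(P)=0$.
\item[(b)] If $m_P<\infty$, then $m_PP(N)\in\mathbb Z$. Moreover, let $y$ be an $m_P$-th root of a local equation of $P$. After a substitution $u_i=y^{\nu_i(P)}u_i'$ with $\nu_i(P)\in\mathbb Z$, the form $y^{m_PP(N)}\omega$ is regular at the generic point of $\{y=0\}$.
\end{enumerate}
We write
$$\Gamma:=\lfloor\Delta\rfloor,\qquad K_t:=K_X+\Delta+tN,\qquad\ell_t:=\ell_{X,\Delta}-t\varphi.$$
\end{defn}

Multiplying the $u_i$ by rational functions on $X$ does not change $o$. So in case (b), $\varphi(P)=l_P/m_P$ with $l_P\in\mathbb N$. Replacing $(\omega,N)$ by $(g\omega,N-\Div g)$ does not change $\varphi$.

For $\alpha\in\Rr$ and a divisor $G$, the function $\ell_t(P)+\alpha\varphi(P)+P(G)$ is unchanged when $K_t-\alpha N-G$ is replaced by its pullback to another model. On the extraction $\pi\colon Y\to X$ of a divisor $E$, the \emph{induced structure} is given by $\Delta_Y:=\pi^{-1}_*\Delta+E$ and $N_Y:=\pi^*N-\varphi(E)E$. It is standard, and $K_{t,Y}=\pi^*K_t+\ell_t(E)E$.

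We may take $\nu_i(P)=0$ for almost all $P$, and we put $D_i:=\sum_{m_P<\infty}\frac{\nu_i(P)}{m_P}P$. We call $X$ \emph{small} if it is affine and $D_i\sim_\Qq0$ for all $i$. Every point has a small neighborhood.

\begin{lem}\label{lem:local}
Let $X$ be small, $W$ a resolution of $X$, and $\{\Delta\}\leq\Delta_0\leq\Delta$. Let $E$ be an lc place of $(X,\Delta_0+\mathfrak c^c)$, where this pair is lc at the generic point of the center of $E$. Then for each $\delta>0$, there is $\Theta\geq0$ on $X$ such that
$$E(\Theta)\leq cE(\mathfrak c)-\ell_t(E)+\delta,\qquad P(\Theta)\geq cP(\mathfrak c)-\ell_t(P)-\delta\ell_W(P)\ \text{ for all }P.$$
In particular, $\varphi(E)\geq0$ if $\Delta_0=\Delta$.
\end{lem}

\begin{proof}
First let $t=1$. Write $MD_i=\Div g_i$, and let $X'$ be the normalization of $X$ in the field generated by the $g_i^{1/M}$. The cover is unramified along $\Gamma$, and its ramification index along any other $P$ divides $m_P$. So the crepant pullbacks $\Delta_0'\leq\Delta'$ are effective.

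Substitute $u_i=g_i^{1/M}u_i'$. Let $\Ff'$ be the resulting foliation on $X'\times\mathbb T$, and define $B'$ by $K_{\Ff'}+B'=K_{X'\times\mathbb T}+\Delta'+N$. By (a) and (b), each prime divisor $P'$ on $X'$ satisfies $\varphi(P')\geq0$. If $P'\times\mathbb T$ is invariant, it satisfies $\varphi(P')\geq\ell_{X',\Delta'}(P')$. By \eqref{eq:ld}, this says that $B'\geq(\Delta'\times\mathbb T)^\ninv$.

Apply Proposition \ref{prop:touch} with $U=X'\times\mathbb T$, boundary $\Delta_0'$, $D=\tau=0$, $Z$ the divisor of $\mathfrak c^c$, and a divisor $E'\times\mathbb T$ above $E$. Restrict the result to a general slice $X'\times\{u'\}$, and approximate it by a $\Qq$-Cartier divisor. We obtain a regular function $f$ on $X'$ and $l\in\mathbb N^+$ such that $\frac1l\Div f$ satisfies both inequalities on $X'$.

Replace $f$ by a general linear combination of its Galois conjugates. The second inequality persists, and the first now holds for all conjugates of $E'$. The norm of $f$ gives $\Theta$.

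For general $t$, choose $R\geq0$ not containing the center of $E$, such that $cP(\mathfrak c)\leq\ell_{X,\Delta_0}(P)+P(R)$ for all $P$. Since $\ell_t=t\ell_1+(1-t)\ell_{X,\Delta}$, the divisor $t\Theta+(1-t)(\Delta-\Delta_0+R)$ works. The last assertion follows from $E(\Theta)\geq0$.
\end{proof}

\subsection{Divisors computing the threshold}

\begin{prop}\label{prop:attain}
Let $(X,\Delta,N,\omega)$ be a standard structure. Let $\Delta_0$ be a $\Qq$-divisor such that $\{\Delta\}\leq\Delta_0\leq\Delta$ and $(X,\Delta_0)$ is klt. Put $\ell:=\ell_{X,\Delta_0}$, and assume that $\mu:=\inf_P\ell_t(P)/\ell(P)<0$. Then:
\begin{enumerate}
\item The infimum is attained. There are finitely many minimizers whose centers contain the centers of all minimizers.
\item Every exceptional minimizer $E$ has an extraction $\pi\colon Y\to X$. The pair $(Y,\pi^{-1}_*\Delta_0+cE)$ is klt for $0\leq c<1$ and lc for $c=1$.
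\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{eq:lower}, $\ell_t(P)\geq-P(R)$ for some $R\geq0$, so $\mu$ is finite. The statements are local, so we may assume that $X$ is small. We normalize divisorial valuations by $\ell=1$.

Let $(v_j)$ be a family of divisorial valuations with $\ell_t(v_j)\to\mu$ along an ultrafilter. For each regular function $g\neq0$, the numbers $v_j(g)$ are bounded. So $v:=\lim v_j$ is a real valuation. It is nontrivial since $v(R)\geq-\mu$. Let $\xi$ be the generic point of its center. Put $\mathfrak a_m:=\{g\mid v(g)\geq m\}$ and $h(P):=P(\mathfrak a_\bullet)$. Then $P(\Theta)\geq v(\Theta)h(P)$ for every $\Theta\geq0$.

\medskip

\noindent\textbf{Step 1}. We construct almost minimizing lc places. Fix a resolution $W$ and an effective divisor $R_1$ on $W$ with $-R_1$ sufficiently ample$/X$. Let $\mathfrak c_m$ be the pushforward of $\mathcal J(W,\mathfrak a_\bullet^m)\otimes\Oo(-R_1)$. By (R3), applied also to the $v_j$, there is a constant $C$ such that
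$$v(\mathfrak c_m)\geq m-C,\qquad P(\mathfrak c_m)\leq mh(P)+C\ell(P).$$
Let $c_m$ be the lc threshold of $\mathfrak c_m$ with respect to $(X,\Delta_0)$, taken either on $X$ or at $\xi$. Let $E_m$ be a normalized divisorial valuation computing it, and put $\kappa_m:=c_mv(\mathfrak c_m)$.

For $c<c_m$, the ideal $\mathcal J(X,\Delta_0+\mathfrak c_m^c)$ contains a function $g$ with $v(g)=0$, and $cv_j(\mathfrak c_m)\leq1+v_j(g)$. Hence $\kappa_m\leq1$ and $c_m\to0$. From $1\leq c_m(mh(E_m)+C)$ we get $\kappa_mh(E_m)\geq1-o(1)$.

Apply Lemma \ref{lem:local} to $E_m$, and evaluate the second inequality on the $v_j$. Letting $\delta\to0$, we get
$$1-\mu\ \geq\ 1-\ell_t(E_m)\ \geq\ (\kappa_m-\mu)h(E_m)\ \geq\ (1-o(1))\Big(1-\frac\mu{\kappa_m}\Big).$$
Since $\mu<0$, it follows that $\kappa_m\to1$ and $\ell_t(E_m)\to\mu$.

\medskip

\noindent\textbf{Step 2}. We prove (2). Take $v_j=v=E/\ell(E)$ and use the thresholds on $X$. The log discrepancy of $E$ for the lc pair $(X,\Delta_0+\mathfrak c_m^{c_m})$ is $(1-\kappa_m)\ell(E)$, which tends to $0$. Decrease $c_m$ slightly and apply (R6).

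\medskip

\noindent\textbf{Step 3}. We put the $E_m$ into a bounded family. Use the thresholds at $\xi$, and let $\mathfrak m\subset\Oo_{X,\xi}$ be the maximal ideal. For $m\gg0$ we have $h(E_m)\geq\frac12$, so $E_m(\mathfrak m)\geq\frac12v(\mathfrak m)$ and $E_m$ is centered at $\xi$. If $\xi$ has codimension one, then $\bar\xi$ is a minimizer.

Otherwise, extract $E_m$ near $\xi$ by (R6), and take an $n$-complement by (R5). We choose $n$ independent of $m$, with $n(K_X+\Delta_0)$ Cartier. Put $\mathfrak q_m:=\{g\in\Oo_{X,\xi}\mid E_m(g)\geq n\}$. The complement has the form $\Delta_0+\frac1n\Div g$ with $g\in\mathfrak q_m$. So $(X,\Delta_0+\mathfrak q_m^{1/n})$ is lc at $\xi$, and $E_m$ is an lc place. Moreover, all the $\mathfrak q_m$ contain a fixed power of $\mathfrak m$.

Let $\mu_m$ be the infimum of $\ell_t/\ell$ over the lc places of this pair at $\xi$. Then $\mu_m\to\mu$. On a log resolution, these lc places are the rational rays in finitely many cones of monomial valuations. On each cone, $\ell$, $\ell_{X,\Delta}$ and $P\mapsto P(N)$ are linear. The function $o$ is the minimum of finitely many integral linear forms, given by the Newton polyhedron of the coefficients of $\omega$ in a logarithmic frame. Hence $\mu_m$ is attained by a divisor centered at $\xi$.

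\medskip

\noindent\textbf{Step 4}. We show that $\mu_m$ is constant along a subsequence. Choose a morphism $X\to S:=\mathbb A^{\dim\bar\xi}$ that is generically finite on $\bar\xi$. The $\mathfrak q_m$ have bounded colength. So they are given by rational sections $s_m$ of a relative Hilbert scheme $\mathcal H\to S$ of finite type. After passing to a subsequence, we may replace $\mathcal H$ by a subvariety such that each of its proper closed subsets contains only finitely many $s_m$.

Shrinking $\mathcal H$, we may assume that it is smooth over $S$. We may also assume that there is a log resolution $\mathcal W\to X\times_S\mathcal H$ of the universal ideal, $\Delta$, $N$ and the poles of $\omega$, which is log smooth over $\mathcal H$. Its pullback $W_m$ by $s_m$ is a log resolution as in Step 3, and the linear functions there are independent of $m$.

It remains to control the Newton polyhedra. The sheaf of logarithmic $1$-forms on $W_m$ is the quotient of that of $\mathcal W$ by the conormal bundle of $s_m$. So its restriction to a fiber over $S$, together with the image of $\omega$, depends only on the $1$-jet of $s_m$. The Newton polyhedra can be read off from a general such fiber. As a function on the space of $1$-jets of sections of $\mathcal H\to S$, they are generically constant on each subvariety, because a Newton polyhedron has finitely many vertices. By Noetherian induction, only finitely many occur.

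Thus $\mu_m=\mu$ for some $m$, and there is a minimizer centered at $\xi$.

\medskip

\noindent\textbf{Step 5}. Let $Z$ be a component of the closure of the union of the centers of minimizers. Choose an ultrafilter on the set of minimizers centered in $Z$ such that each proper closed subset of $Z$ contains almost none of the centers. The center of the limit $v$ contains $Z$. By Steps 3 and 4, $Z$ is the center of a minimizer. This proves (1).
\end{proof}

\section{ACC for interpolated thresholds}\label{sec:acc}

We keep $t\in(0,1]$ fixed. The positive number $\eta$ is always small in terms of $t$ and the dimension.

\subsection{Almost trivial structures and adjunction}

\begin{defn}
A standard structure is \emph{$\eta$-almost lc} if $(X,\Delta)$ is lc and there are $0\leq\alpha\leq\eta$ and $0\leq G\leq\eta\Gamma$ such that
\begin{equation}\label{eq:almost}
\ell_t(P)+\alpha\varphi(P)+P(G)\geq0\quad\text{for all $P$ over $X$}.
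\end{equation}
Let $X\to T$ be a contraction. The structure is \emph{$\eta$-trivial$/T$} if, in addition, $K_t\equiv_T\alpha N+G$, and there is an lc pair $(X,\Delta^+)$ with $K_X+\Delta^+\equiv_T0$ and $\Delta^+\geq\Delta-\eta\Gamma$.
\end{defn}

By (R4), the existence of $\Delta^+$ already implies that $(X,\Delta)$ is lc. By the negativity lemma, being $\eta$-trivial is therefore preserved by birational contractions$/T$ to $\Qq$-factorial klt varieties. If $(X,\Delta)$ is lc and $\ell_t\geq0$, then \eqref{eq:almost} holds for all $0\leq\alpha\leq t$ and $G\geq0$.

\begin{lem}\label{lem:dlt}
Consider an $\eta$-almost lc structure and a reduced divisor $\Gamma_1$ with $\Supp G\subset\Gamma_1\subset\Gamma$. Then the pullbacks of $K_X+\Delta$, $N$ and $G$ to a $\Qq$-factorial dlt model of $(X,\Delta-\Gamma_1)$ define an $\eta$-almost lc standard structure.
\end{lem}

\begin{proof}
An exceptional divisor $P$ satisfies $\ell_{X,\Delta}(P)=P(\Gamma_1)=0$. So $\varphi(P)\leq0$ by \eqref{eq:almost}, and $\varphi(P)\geq0$ by Lemma \ref{lem:local}.
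\end{proof}

\begin{lem}\label{lem:adj}
Consider an $\eta$-trivial structure with respect to $f\colon X\to T$, such that $K_t$ is ample$/T$. Let $S$ be a component of $\Gamma$ with $S(G)=0$, $S(\Delta^+)=1$ and $\dim f(S)<\dim S$. Then there is an $\eta$-trivial structure over $T'$ on a birational model $S'$ of $S$, such that $\dim T'<\dim S'$ and $K_{t,S'}$ is big$/T'$.
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:dlt} with $\Gamma_1=\Gamma-S$. Then $(X,S+\{\Delta\})$ is plt, so $S$ is normal, and $K_t|_S$ is big$/T$. Rescale $\omega$ so that $o(S)=S(N)=0$. Let $z$ be an equation of $S$ at its generic point, and write $\omega=\omega_1\wedge d\log z+\omega_2$. Put
$$\omega_S:=\omega_1|_S\wedge d\log u_{k+1}+\omega_2|_S,\qquad N_S:=N|_S,\qquad K_S+\Delta_S:=(K_X+\Delta)|_S.$$
Locally, $\omega_S$ is the limit of $\omega$ under the substitution $z=\lambda u_{k+1}$ as $\lambda\to0$. So it defines a foliation.

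Let $P$ be a prime divisor over $S$. On a log resolution of $X$, it is a component of the intersection of $S$ with a divisor $P'$. Let $v_j$ be the monomial valuation with weights $(j,1)$ along $(S,P')$. For $j\gg0$ we have
\begin{equation}\label{eq:adj}
\ell_{X,\Delta}(v_j)=\ell_{S,\Delta_S}(P),\qquad\varphi(v_j)=\varphi_S(P),\qquad v_j(G)=P(G|_S).
\end{equation}
So \eqref{eq:almost} passes to $S$.

We check (a) and (b) for a prime divisor $P$ on $S$. Transversally to $P$, $X$ is a cyclic quotient singularity of some index $m$ \cite[\S3.3]{Kol13}.

Suppose that $P$ lies in another component $S_1$ of $\Gamma$. Near the generic point of $P$, we have $\Delta=S+S_1$, $N$ is integral, and $S_1|_S=\frac1mP$. So $P(\Delta_S)=1$ and $\varphi_S(P)\in\frac1m\mathbb Z$. By \eqref{eq:almost}, $(t-\alpha)\varphi_S(P)\leq\eta/m$. By Lemma \ref{lem:local} and \eqref{eq:adj}, $\varphi_S(P)\geq0$. Hence $\varphi_S(P)=0$.

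Otherwise, at most one component of $\{\Delta\}$ contains $P$, and on the index $m$ cover it is smooth and transverse to $S$. Let $1-1/m'$ be its coefficient, with $m'=1$ if there is none. Then $P(\Delta_S)=1-1/(mm')$. Near a general point of $P$, take the index $m$ cover and then the $m'$-th root of this component. We get a smooth pair $(\tilde X,\tilde S)$, and $\tilde S\to S$ has ramification index $mm'$ along $P$. Multiply $\omega$ by a local equation of $N$, and the $u_i$ by local equations of the $-D_i$. By (a) and (b), the resulting form has at most a logarithmic pole along $\tilde S$ and no other poles in codimension one. So it is a holomorphic logarithmic form, and its restriction to $\tilde S$ is regular. This is (b) for $P$.

Finally, $G|_S\leq\eta\lfloor\Delta_S\rfloor$, and adjunction for $(X,\Delta^+)$ gives $\Delta_S^+$. Let $S'$ be a small $\Qq$-factorialization of $S$, and let $S'\to T'$ be the Stein factorization over $T$.
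\end{proof}

\subsection{The local and the global ACC}

\begin{thm}\label{thm:acc}
For each $d$ there is $\eta=\eta(d,t)>0$ such that the following hold in dimension $\leq d$.
\begin{enumerate}
\item[$(\mathrm L_d)$] Every $\eta$-almost lc structure satisfies $\ell_t\geq0$.
\item[$(\mathrm G_d)$] There is no $\eta$-trivial structure$/T$ with $\dim T<\dim X$ and $K_t$ big$/T$.
\end{enumerate}
\end{thm}

\begin{proof}
Both statements are empty for $d=0$. We use induction on $d$. In each step we consider a sequence of counterexamples with $\eta\to0$. We omit the index and pass to subsequences freely.

\medskip

\noindent\textbf{Step 1}. We show that $(\mathrm G_{d-1})$ implies $(\mathrm L_d)$. By Lemma \ref{lem:dlt}, we may assume that $(X,\{\Delta\})$ is klt. Take a rational number $\theta\in[\sqrt\eta,2\sqrt\eta]$, and put $\Delta_0:=\Delta-\theta\Gamma$. By Proposition \ref{prop:attain}, there are $s\in(0,1)$ and a prime divisor $E$ with $\ell_t(E)<0$ such that
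$$(1-s)\ell_t(P)+s\ell_{X,\Delta_0}(P)=\ell_t(P)+st\varphi(P)+s\theta P(\Gamma)\geq0$$
for all $P$, with equality for $E$. We have $\varphi(E)>0$. Comparing with \eqref{eq:almost} at $E$ gives $s\leq\max\{\eta/t,\eta/\theta\}$, so $s\to0$.

If $E$ lies on $X$, then $m_E<\infty$ and $(1-s)tl_E=1$. This is impossible for small $s>0$, since $l_E$ is an integer. So $E$ is exceptional. Let $\pi\colon Y\to X$ be its extraction, with the induced structure. By Proposition \ref{prop:attain}(2) and (R4), $(Y,\Delta_Y)$ is lc. The divisor $-(K_Y+\Delta_Y)\sim_{\Qq,X}-\ell_{X,\Delta}(E)E$ is semi-ample$/X$. Moreover,
$$K_{t,Y}\equiv_X\ell_t(E)E\equiv_XstN_Y+s\theta\,\pi^{-1}_*\Gamma$$
is ample$/X$. So the induced structure is $s$-trivial$/X$. Lemma \ref{lem:adj} with $S=E$ contradicts $(\mathrm G_{d-1})$.

\medskip

\noindent\textbf{Step 2}. We begin the proof of $(\mathrm G_d)$. Take a sequence of counterexamples with the smallest possible $e:=\dim X-\dim T$. We may shrink $T$ at will.

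The divisor $K_X\equiv_T-\Delta^+$ is not pseudo-effective$/T$. Otherwise $K_t\equiv tN\equiv\alpha N$ on the general fiber, so $K_t$ would not be big. Run a $K_X$-MMP$/T$ and replace $T$ by the base of the resulting Mori fiber space. By minimality, $e$ does not change. So we may assume that $\rho(X/T)=1$, $-K_X$ is ample$/T$, and $\Delta$ is horizontal.

By $(\mathrm L_d)$, we have $\ell_t\geq0$. Also $-(K_X+\Delta)$ is nef$/T$. Otherwise $K_X+\{\Delta\}+c\Gamma\equiv_T0$ with $\Gamma\neq0$ and $1-\eta\leq c<1$, contrary to (R4). So we may choose $\Delta^+\geq\Delta$.

\medskip

\noindent\textbf{Step 3}. We show that the general fibers $V$ are not bounded. Suppose that they are, and take degrees with respect to bounded very ample divisors. Then $\deg K_V$ and $\deg\Supp\Delta$ are bounded. So is $\deg N$, since $(t-\alpha)N\equiv G-K_V-\Delta$. Hence
$$0<\deg K_t=\alpha\deg N+\deg G\to0.$$
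On the other hand,
$$\deg K_t=a+tb-\sum_{P\subset\Supp\{\Delta\}}\frac{1-tl_P}{m_P}\deg P$$
with bounded integers $a,b$. Since $\ell_t\geq0$, we have $0\leq l_P\leq1/t$. Along a subsequence, the number of terms and all of $a,b,l_P,\deg P$ are constant, and the $m_P$ are non-decreasing. Then $\deg K_t$ is non-decreasing, a contradiction.

By (R5), $e\geq2$, and there is a horizontal exceptional divisor $E$ with $\ell_X(E)\to0$.

\medskip

\noindent\textbf{Step 4}. We show that $\Gamma$ has at most one component. Otherwise, there are distinct components $S,S_1$ with $S\equiv_T\lambda S_1$ and $0<\lambda\leq1$. Replace $S$ by $\lambda S_1$ in $G$. The structure is $2\eta$-trivial with $S(G)=0$. Since $e\geq2$, Lemma \ref{lem:adj} contradicts $(\mathrm G_{d-1})$.

\medskip

\noindent\textbf{Step 5}. We construct a sequence as in Step 2 in which $\Gamma$ has one more component. Doing this twice contradicts Step 4 and finishes the proof.

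Let $\pi\colon Y\to X$ be the extraction of $E$, with the induced structure. Then $Y$ is of Fano type over $T$. The crepant pullback of $\Delta^+$ has coefficient $\geq1-\ell_X(E)$ along $E$, so $(Y,\Delta_Y)$ is lc by (R4). Since $-E$ is ample$/X$, $E$ is an lc place of an lc pair $(X,\Delta+\mathfrak c^c)$. By Lemma \ref{lem:local} and the inequality $\ell_t\geq0$, we get $0\leq t\varphi(E)\leq\ell_X(E)$. Also $E(\Delta)\leq\ell_X(E)$. Hence
$$0\leq\beta:=\ell_t(E)+\alpha\varphi(E)+E(G)\to0.$$
With $G_Y:=\pi^{-1}_*G+\beta E$, the induced structure is $\eta'$-trivial$/T$, where $\eta'\to0$. The divisor $K_{t,Y}=\pi^*K_t+\ell_t(E)E$ is big$/T$.

Run a $(-E)$-MMP$/T$ with scaling of $\pi^*K_t$. The transforms of $E$ and $\pi^*K_t$ are positive on every contracted ray, and hence so is the transform of $K_{t,Y}$. After finitely many flips, we reach a contraction $Y'\to X'$ which is divisorial or of fiber type. In the second case $\dim X'>\dim T$, since $E$ is not big$/T$. This contradicts the minimality of $e$. So $Y'\to X'$ contracts a divisor $S\neq E$.

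Suppose that $S$ is the transform of $\Gamma$. It is negative on the contracted ray, so
$$K_{t,Y'}\equiv_{X'}\lambda(\alpha N_{Y'}+\beta E)\quad\text{for some }0<\lambda\leq1.$$
By $(\mathrm L_d)$, $\ell_t\geq0$ on $Y'$. So Lemma \ref{lem:adj} applies to $Y'\to X'$ and $S$, which contradicts $(\mathrm G_{d-1})$.

Hence $S$ is not a component of $\Gamma$. The structure on $X'$ is $\eta'$-trivial$/T$, with $K_{t,X'}$ big$/T$ and $\rho(X'/T)=1$. Its reduced boundary consists of $E$ and the transform of $\Gamma$, as required.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $\omega$ be a rational form that defines $\Ff$. For a $\Qq$-factorial klt model $Y\to X$, let $\Gamma_Y$ be the sum of the strict transform of $D$ and the exceptional divisors. For $m\in\mathbb N^+\cup\{\infty\}$, put
$$\Delta:=\Big(1-\frac1m\Big)\Gamma_Y,\qquad N:=-\Div\omega-(\Delta-\Delta^\ninv).$$
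This is a standard structure $\mathfrak S_m(Y)$ with $k=0$. By \eqref{eq:ld}, $\ell_1=\ell_{\Ff_Y,\Delta^\ninv}$.

Fix $m<\infty$. We consider models on which $(Y,\Delta)$ is klt, starting with a log resolution. Let $t_Y\in(0,1]$ be the largest $t$ such that $\ell_t\geq0$.

Suppose that $t_Y<1$, and apply Proposition \ref{prop:attain} with $t=1$ and $\Delta_0=\Delta$. The minimizers are the divisors with $\ell_{t_Y}=0$, and they are exceptional over $Y$. Let $E$ be a minimizer whose center $Z$ is maximal, and let $Y'\to Y$ be its extraction. The pair underlying $\mathfrak S_m(Y')$ is klt. The functions $\ell'_t$ of $\mathfrak S_m(Y')$ satisfy
$$\ell'_{t_Y}(P)=\ell_{t_Y}(P)+\frac{1-t_Y(1-\epsilon_\Ff(E))}m\,P(E).$$
Since $E$ is the preimage of $Z$, the zeros of $\ell'_{t_Y}$ are the zeros of $\ell_{t_Y}$ whose centers are not contained in $Z$. By Proposition \ref{prop:attain}(1), no zeros remain after finitely many such extractions, and then the threshold has strictly increased.

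If this process never reaches the threshold $1$, we get models $Y_i$ whose thresholds $t_i$ increase strictly to some $t\leq1$. On $Y_i$ we have $\ell_t+(t-t_i)\varphi\geq0$. By Theorem \ref{thm:acc}, $\ell_t\geq0$ on $Y_i$ for $i\gg0$, a contradiction.

So for each $m$, there is a model $Y_m$ such that $(Y_m,(1-\frac1m)\Gamma_{Y_m})$ is klt and $(Y_m,\Ff_{Y_m},(1-\frac1m)\Gamma^\ninv_{Y_m})$ is lc. For $m\gg0$, $(Y_m,\Gamma_{Y_m})$ is lc by (R4). Then $\mathfrak S_\infty(Y_m)$ is $\frac1m$-almost lc for $t=1$, with $\alpha=0$ and $G=\frac1m\Gamma^\ninv_{Y_m}$. By Theorem \ref{thm:acc}, $(Y_m,\Ff_{Y_m},\Gamma^\ninv_{Y_m})$ is lc for $m\gg0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Apply Theorem \ref{thm:B} with $D=\Supp B$. Since $B_Y\leq\Gamma^\ninv$, the triple $(Y,\Ff_Y,B_Y)$ is lc. Theorem \ref{thm:mmp} gives (1)--(3), and also the last sentence of the theorem.

Suppose that $K_\Ff+B$ is $\Rr$-Cartier. Then
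$$K_{\Ff_Y}+B_Y=h^*(K_\Ff+B)+\sum_E\ell_{\Ff,B}(E)E,$$
where $E$ runs over the exceptional divisors. Run a $(K_{\Ff_Y}+B_Y)$-MMP$/X$ with scaling of an ample divisor. By Theorem \ref{thm:mmp}(3), after finitely many steps $K_{\Ff_Y}+B_Y$ is a limit of movable$/X$ divisors. By the general negativity lemma \cite[Lemma 3.3]{Bir12}, an exceptional divisor with this property has no positive coefficient. Hence all the remaining exceptional divisors satisfy $\ell_{\Ff,B}(E)\leq0$. The new $Y$ is $\Qq$-factorial klt and the triple on it is lc, so (1)--(3) hold on it as well.
\end{proof}

\end{document}
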